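# Fixed points in superreflexive spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact-valued map on a non-empty closed bounded convex subset of a superreflexive Banach space has a fixed point, provided it is nonexpansive for the Hausdorff distance. No convexity of the values is required, nor any further condition on the norm. Such maps are the distributors belonging to a saturated class of conical weights. By composing resolvents within this class, we turn a map without fixed points into Lipschitz paths that bend at too many scales. A variant of the construction shows that every renorming of $c_0$ has the weak fixed point property for single-valued maps.

## 1. Introduction

Sam Nadler [1969] showed that Banach's contraction principle survives when points are replaced by sets, and the distance between points by the Hausdorff distance
$$H(A,B)=\max\Big\{\sup_{a\in A}d(a,B),\ \sup_{b\in B}d(b,A)\Big\}.$$
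The case of Lipschitz constant 1 has proved much harder. Let $C$ be a non-empty closed bounded convex subset of a Banach space $X$. Let $T$ assign to each $x\in C$ a non-empty compact set $Tx\subseteq C$, in such a way that $H(Tx,Tx')\leq\|x-x'\|$. For which $X$ must there be a point with $x\in Tx$? Simeon Reich [1983] asked whether the single-valued fixed point theory carries over to this setting; see [Domínguez Benavides and Gavira, 2010] for a survey.

Following work on Hilbert spaces [Markin, 1968] and spaces with Opial's property [Lami Dozo, 1973], Teck-Cheong Lim [1974] settled the uniformly convex case. For convex values, fixed points are also known to exist when asymptotic centres are compact [Kirk and Massa, 1990], in nearly uniformly convex spaces [Domínguez Benavides and Lorenzo Ramírez, 2004], and in uniformly smooth spaces [Domínguez Benavides and Gavira, 2007]. All of these are conditions on the given norm. To our knowledge the problem has remained open for uniformly non-square spaces, for reflexive subspaces of $L_1$, and even for Hilbert space with an arbitrary equivalent norm.

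We shall prove that a fixed point exists in *every superreflexive space* (Theorem 5.2). We use the language of [Stubbe, 2009], where it is observed that the Hausdorff distance comes from a *saturated class of conical weights*. Subsets are thereby treated as generalised points, and set-valued maps as distributors that can be composed. Although $T$ need not have a continuous selection, an approximate asymptotic centre can still be transported along a composite of resolvents of $T$. It arrives as a compact conical weight, and such a weight is never a better centre than an ordinary point. This gives a lower bound for the second differences of certain paths (Proposition 4.3), and superreflexivity then forces asymptotic radii to shrink.

For single-valued maps the superreflexive case is a classical question in its own right [Goebel and Kirk, 1990]. Maurey [1981] treated reflexive subspaces of $L_1$, and [García-Falset *et al.*, 2006] uniformly non-square spaces. Maurey also treated isometries of superreflexive spaces (see [Elton *et al.*, 1983]), and the plan of contradicting superreflexivity with metric midpoints that are not affine midpoints is his. We understand that a single-valued theorem for all reflexive spaces was announced by OpenAI in 2026. We have not been able to confirm or consult it, and we claim no priority for the single-valued case of Theorem 5.2. Single-valued theorems are not known to imply their set-valued counterparts, and we use none.

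We do not settle the set-valued problem for arbitrary reflexive spaces. For single-valued maps, however, our construction also applies to some non-reflexive spaces, among them all renormings of $c_0$ (Proposition 5.6).

## 2. Preliminaries

### 2.1 Presheaves and distributors

Following [Lawvere, 1973], we regard a metric space as a category enriched in $[0,\infty]$. Only ordinary metric spaces will occur, and we spell out what is needed for them.

A **presheaf** on $C$ is a function $\phi\colon C\to[0,\infty]$ with $\phi(y)\leq d(y,y')+\phi(y')$. It is **representable** if it is $d(-,x)$ for a point $x$, and **conical** if it is $d(-,A)$ for a subset $A$. A **distributor** from $C$ to $C'$ is a function $\Phi(y,x)$ on $C'\times C$ which is a presheaf in each variable. Distributors act on presheaves, and compose, by
$$(\Phi\otimes\phi)(y)=\inf_x\big(\Phi(y,x)+\phi(x)\big),\qquad(\Psi\otimes\Phi)(-,x)=\Psi\otimes\Phi(-,x).$$
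A distributor **belongs to** a class of presheaves if each $\Phi(-,x)$ does. The class is **saturated** if it contains the representables and the distributors belonging to it are closed under composition [Stubbe, 2009, Proposition 4.2]. That paper shows that the conical presheaves are saturated and carry the Hausdorff distance. In symmetric form, the latter says that
$$H(A,B)=\sup_y|d(y,A)-d(y,B)|.\tag{1}$$

### 2.2 Compact conical presheaves

Write $\mathcal K(C)$ for the set of non-empty compact subsets of $C$. We identify each $A\in\mathcal K(C)$ with the **compact conical presheaf** $d(-,A)$. For $0\leq\lambda\leq1$, a **$\lambda$-map** from $C$ to $C'$ is a function $T\colon C\to\mathcal K(C')$ with $H(Tx,Tx')\leq\lambda\, d(x,x')$. By compactness of the values, this means:
$$\text{for all }x,x'\text{ and }y\in Tx\text{ there is }y'\in Tx'\text{ with }d(y,y')\leq\lambda\, d(x,x').\tag{2}$$
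A 1-map is called **nonexpansive**. By (1), the formula $\Phi_T(y,x)=d(y,Tx)$ identifies nonexpansive maps with the distributors belonging to the class of compact conical presheaves. For $A\subseteq C$ we put $T[A]=\bigcup_{x\in A}Tx$.

**Proposition 2.1** *Let $T$ be a $\lambda$-map from $C$ to $C'$, and $S$ a $\mu$-map from $C'$ to $C''$.*

1. *If $A\in\mathcal K(C)$, then $T[A]$ is compact and $\Phi_T\otimes d(-,A)=d(-,T[A])$.*
2. *The composite $ST\colon x\mapsto S[Tx]$ is a $\lambda\mu$-map, and $\Phi_{ST}=\Phi_S\otimes\Phi_T$.*

*In particular, the class of compact conical presheaves is saturated.*

*Proof*: Let $y_i\in Tx_i$ with $x_i\in A$. Passing to a subsequence, we have $x_i\to x\in A$. By (2) there are $y_i'\in Tx$ with $d(y_i,y_i')\to0$, so a subsequence of $(y_i)$ converges to a point of $Tx$. Thus $T[A]$ is compact. For $a\in A$ we have $d(y,Ta)\leq d(y,Tx)+d(x,a)$, with equality at $x=a$. Taking infima over $x$ and $a$ gives the formula in the first statement. The second statement follows from the first and two applications of (2). $\Box$

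**Example 2.2** On the closed unit disc put $T(re^{i\theta})=\{\pm re^{i\theta/2}\}$. Away from the origin the local branches have derivatives of norm 1, so lifting segments shows that $T$ is nonexpansive. It has no continuous selection, because the branches are exchanged on going round the origin. So the set-valued problem cannot be reduced to the single-valued one by selection.

### 2.3 Paths in superreflexive spaces

A Banach space $(X,\|\cdot\|)$ is **superreflexive** if and only if it has an equivalent uniformly convex norm [Enflo, 1972]; the reader may take this as the definition. For points $y_0,\dots,y_N$ of $X$ and $1\leq m\leq k\leq N-m$, we write
$$\Delta_my_k=y_{k+m}-2y_k+y_{k-m}.$$
Superreflexivity is used only through the following lemma, which says that a Lipschitz path is nearly straight at most scales. The argument is of a standard kind (compare [Bates *et al.*, 1999]).

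**Lemma 2.3** *Let $X$ be superreflexive and $\eta>0$. There is a constant $M$ such that, whenever $2^J\leq N$ and $y_0,\dots,y_N\in X$ satisfy $\|y_k-y_{k-1}\|\leq\ell/N$ for all $k$,*
$$\sum_{j=0}^{J-1}\ 2^{-j}\sum_{k=2^j}^{N-2^j}\|\Delta_{2^j}y_k\|\ \leq\ \ell\,(\eta J+M).$$

*Proof*: Choose an equivalent uniformly convex norm with $|\cdot|\leq\|\cdot\|$, and put
$$g(u,v)=\frac{|u|^2+|v|^2}{2}-\Big|\frac{u+v}{2}\Big|^2\ \geq\ \Big(\frac{|u|-|v|}{2}\Big)^2.$$
There is a $\delta>0$ such that $g(u,v)\geq\delta$ whenever $\|u\|,\|v\|\leq1$ and $\|u-v\|\geq\eta$. Otherwise, along some sequence of such pairs, $|u|$, $|v|$ and $|(u+v)/2|$ would have a common limit, and uniform convexity would give $|u-v|\to0$. With $M=2/\delta$ we therefore have
$$\|u-v\|\leq\eta+Mg(u,v)\qquad\text{for }\|u\|,\|v\|\leq1.\tag{3}$$

We may assume $\ell=1$. Extend the path by $y_k=y_0$ for $k<0$ and $y_k=y_N$ for $k>N$, and put
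$$u^m_k=\frac Nm(y_{k+m}-y_k),\qquad E_m=\frac1N\sum_{k\in\mathbb Z}|u^m_k|^2.$$
These sums have finitely many non-zero terms, $\|u_k^m\|\leq1$, and $E_1\leq1$. The vectors $u^m_k$ and $u^m_{k-m}$ have difference $\frac Nm\Delta_my_k$ and midpoint $u^{2m}_{k-m}$. Apply (3) to them for the at most $N$ indices $m\leq k\leq N-m$. Since $g\geq0$, we obtain
$$\frac1m\sum_{k=m}^{N-m}\|\Delta_my_k\|\leq\eta+\frac MN\sum_{k\in\mathbb Z}g(u_k^m,u^m_{k-m})=\eta+M(E_m-E_{2m}).$$
Now add these inequalities for $m=1,2,4,\dots,2^{J-1}$. $\Box$

## 3. Interlude: resolvents

From now on $C$ is a non-empty closed bounded convex subset of a Banach space $X$, its diameter is $D$, and $T\colon C\to\mathcal K(C)$ is nonexpansive. The **defect** of a point is $e(x)=d(x,Tx)$. This is a 2-Lipschitz function whose zeros are the fixed points of $T$.

The purpose of this section is to show that the resolvents of $T$ belong to the same saturated class as $T$ itself. The ingredients are known [Nadler, 1969; Lim, 1985; Saint Raymond, 1994], but Proposition 2.1 makes the proofs short enough to include.

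**Lemma 3.1** *Let $S$ be a $\lambda$-map from $C$ to $C$ with $\lambda<1$. Then $F=\{y\mid y\in Sy\}$ is non-empty and compact, and $d(v,F)\leq d(v,Sv)/(1-\lambda)$ for every $v\in C$.*

*Proof*: Put $v_0=v$ and choose $v_1\in Sv$ nearest to $v$. By (2) we can successively choose $v_{i+1}\in Sv_i$ with $\|v_{i+1}-v_i\|\leq\lambda\|v_i-v_{i-1}\|$. This sequence converges to a point $y$ with $\|y-v\|\leq d(v,Sv)/(1-\lambda)$. Continuity of $x\mapsto d(x,Sx)$ shows that $y\in F$ and that $F$ is closed.

Every $y\in F$ lies in $S^iy$, and $S^i$ is a $\lambda^i$-map by Proposition 2.1. So $F$ lies within distance $\lambda^iD$ of the compact set $S^iv$, for every $i$. Hence $F$ is totally bounded. $\Box$

For an integer $n\geq1$, the **resolvent** $R_n$ of $T$ is defined by
$$R_n(x)=\Big\{y\in C\ \Big|\ y\in\tfrac1nx+\big(1-\tfrac1n\big)Ty\Big\}.$$

**Proposition 3.2** *Each $R_n$ is a nonexpansive map $C\to\mathcal K(C)$. Moreover, for all $x,v\in C$:*

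1. *$e(y)\leq D/n$ for every $y\in R_n(x)$,*
2. *$d(v,R_n(x))\leq\|v-x\|+n\,e(v)$.*

*Proof*: The set $R_n(x)$ consists of the fixed points of the $(1-\frac1n)$-map $S_x(y)=\frac1nx+(1-\frac1n)Ty$. By Lemma 3.1 it is non-empty and compact, and
$$d(v,R_n(x))\leq n\,d(v,S_xv).$$
Since $d(v,S_xv)\leq\frac1n\|v-x\|+e(v)$, this gives the second statement. If $v\in R_n(x')$, then $d(v,S_xv)\leq\frac1n\|x-x'\|$, so the same inequality shows that $R_n$ is nonexpansive. Finally, if $y=\frac1nx+(1-\frac1n)w$ with $w\in Ty$, then $e(y)\leq\|y-w\|\leq D/n$. $\Box$

## 4. Asymptotic radii vs. second differences

No assumption on $X$ is needed in this section. An ultrafilter $p$ on $C$ is **almost fixed** if $\lim_{y\to p}e(y)=0$. Such ultrafilters exist by Proposition 3.2. For any ultrafilter $p$ on $C$ and any $z\in C$ we put
$$r(p,z)=\lim_{y\to p}\|y-z\|,\qquad\chi(p)=\inf_{z\in C}r(p,z),$$
and we call $\chi(p)$ the **asymptotic radius** of $p$. This is an infimum over representable presheaves. It does not drop when all compact conical presheaves are admitted:

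**Lemma 4.1** *For every $Q\in\mathcal K(C)$ we have $\lim_{y\to p}d(y,Q)\geq\chi(p)$.*

*Proof*: For each $y$ choose a nearest point $q(y)\in Q$. By compactness, $q(y)$ converges in norm along $p$ to some $z\in Q$. Then $\lim_{y\to p}d(y,Q)=r(p,z)$. $\Box$

We now build a path of almost fixed ultrafilters. Fix an almost fixed $p$, a point $a\in C$ and an integer $N\geq2$. Put
$$t=1/N,\qquad\lambda=1-t,\qquad B_n(x)=R_n(ta+\lambda x).$$
By Proposition 3.2, each $B_n$ is a $\lambda$-map, and we can choose points $b_n(x)\in B_n(x)$ such that
$$\|b_n(x)-x\|\leq t\|x-a\|+n\,e(x),\qquad e(b_n(x))\leq D/n.\tag{4}$$
No regularity of $x\mapsto b_n(x)$ is required. On the set $\Omega$ of all tuples $(n_N,\dots,n_1,y_0)$ with integers $n_k\geq1$ and $y_0\in C$, define functions $y_1,\dots,y_N$ by
$$y_k=b_{n_k}(y_{k-1}).$$

Let $\mathcal U$ be a free ultrafilter on the positive integers. For bounded real functions on $\Omega$, put
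$$L_k=\lim_{n_k\to\mathcal U}\ \cdots\ \lim_{n_1\to\mathcal U}\ \lim_{y_0\to p},\qquad L=L_N.$$
The order of the limits matters: while $L_k$ is being computed, the variables $n_{k+1},\dots,n_N$ are held fixed. The functional $L$ is the limit along an ultrafilter $\mathcal W$ on $\Omega$, namely the iterated product of these ultrafilters. Let $p_k$ be the image of $\mathcal W$ under $y_k$, so that $p_0=p$. Since $y_k$ does not depend on $n_{k+1},\dots,n_N$, every bounded $f\colon C\to\mathbb R$ satisfies
$$L_i\,f(y_k)=\lim_{y\to p_k}f(y)\qquad\text{for }k\leq i\leq N.\tag{5}$$

**Proposition 4.2** *Every $p_k$ is almost fixed, and $r(p_k,a)\leq(1+t)^k\,r(p,a)$. For $k\geq1$,*
$$L\|y_k-y_{k-1}\|\leq t(1+t)^{k-1}\,r(p,a).$$

*Proof*: For $k\geq1$ we have $e(y_k)\leq D/n_k$, so $p_k$ is almost fixed. Thus $L_{k-1}e(y_{k-1})=0$ for every $k\geq1$. Take $x=y_{k-1}$ and $n=n_k$ in (4), and apply $L_{k-1}$. As $n_k$ is held fixed, the term $n_ke(y_{k-1})$ disappears. Applying the remaining limits gives
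$$L\|y_k-y_{k-1}\|\leq t\,r(p_{k-1},a).$$
Hence $r(p_k,a)\leq(1+t)\,r(p_{k-1},a)$, and both estimates follow by induction. $\Box$

So the steps of the path are short. The next proposition, on which everything depends, says that the path must bend unless its asymptotic radii decrease. We abbreviate $\chi_k=\chi(p_k)$.

**Proposition 4.3** *For $1\leq m\leq k\leq N-m$,*
$$L\|\Delta_my_k\|\ \geq\ (1-\lambda^m)\chi_k+(\chi_k-\chi_{k-m}).$$

*Proof*: Let $z,z'\in C$, and fix $n_{k+1},\dots,n_N$. By Proposition 2.1, the composite
$$S=B_{n_{k+m}}\cdots B_{n_{k+1}}$$
is a $\lambda^m$-map. In particular
$$Q=\tfrac12\big(Sz+z'\big)$$
is a non-empty compact subset of $C$. It does not depend on $n_k,\dots,n_1,y_0$.

For all values of the latter variables we have $y_{k+m}\in Sy_k$. By (2) there is a $w\in Sz$ with $\|y_{k+m}-w\|\leq\lambda^m\|y_k-z\|$. Consequently
$$2\,d(y_k,Q)\leq\|2y_k-w-z'\|\leq\|\Delta_my_k\|+\lambda^m\|y_k-z\|+\|y_{k-m}-z'\|.$$
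Apply $L_k$ to the first and last expressions. By (5) and Lemma 4.1,
$$2\chi_k\leq L_k\|\Delta_my_k\|+\lambda^m\,r(p_k,z)+r(p_{k-m},z').$$
This holds for every choice of $n_{k+1},\dots,n_N$, so we may take the remaining limits and replace $L_k$ by $L$. Taking infima over $z$ and $z'$ then gives $2\chi_k\leq L\|\Delta_my_k\|+\lambda^m\chi_k+\chi_{k-m}$. $\Box$

## 5. Superreflexivity and fixed points

### 5.1 Reducing the radius

**Proposition 5.1** *Suppose that $X$ is superreflexive. Let $p$ be almost fixed, let $a\in C$, and put $r=r(p,a)$. There are an almost fixed ultrafilter $q$ and a point $b\in C$ such that*
$$r(q,b)\leq\tfrac34r\qquad\text{and}\qquad\|a-b\|\leq4r.$$

*Proof*: If $r=0$, take $q=p$ and $b=a$. Assume $r>0$. Let $M$ be the constant of Lemma 2.3 for $\eta=1/18$, and choose an integer $J>18M$. For fixed $m$, the number
$$c(N,m)=\frac34\cdot\frac{(N-2m+1)\big(1-(1-\frac1N)^m\big)}{m}+\frac34-\Big(1+\frac1N\Big)^m$$
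tends to $\frac34+\frac34-1=\frac12$ as $N\to\infty$. Choose $N\geq2^{J+1}$ so large that $c(N,m)\geq\frac13$ for $m=1,2,4,\dots,2^{J-1}$. Carry out the construction of Section 4 with these $p$, $a$ and $N$.

We claim that $\chi_k<\frac34r$ for some $k$. Suppose not. By Proposition 4.2 we then have
$$\tfrac34r\leq\chi_k\leq(1+t)^kr\qquad\text{for }0\leq k\leq N.$$
For each $m=2^j$ with $j<J$, sum the inequality of Proposition 4.3 over $k$. The differences $\chi_k-\chi_{k-m}$ telescope, and we find
$$\begin{aligned}
L\sum_{k=m}^{N-m}\|\Delta_my_k\|
&\geq(1-\lambda^m)\sum_{k=m}^{N-m}\chi_k+\sum_{k=N-2m+1}^{N-m}\chi_k-\sum_{k=0}^{m-1}\chi_k\\
&\geq(1-\lambda^m)(N-2m+1)\tfrac34r+m\cdot\tfrac34r-m(1+t)^mr\\
&=m\,r\,c(N,m)\ \geq\ mr/3.
\end{aligned}$$
Dividing by $m$ and summing over $j$ gives
$$L\ \sum_{j=0}^{J-1}2^{-j}\sum_{k=2^j}^{N-2^j}\|\Delta_{2^j}y_k\|\ \geq\ \frac{rJ}{3}.\tag{6}$$

On the other hand, $(1+t)^N<3$, so Proposition 4.2 gives $L\|y_k-y_{k-1}\|<3r/N$ for each $k$. Thus all $N$ steps have length at most $3r/N$ on a set belonging to $\mathcal W$. On that set Lemma 2.3 applies with $\ell=3r$, so the left side of (6) is at most $3r(J/18+M)$. Therefore $J/3\leq J/6+3M$, contrary to $J>18M$. This proves the claim.

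Choose $k$ and $b\in C$ with $r(p_k,b)<\frac34r$, and put $q=p_k$. Then $q$ is almost fixed, and
$$\|a-b\|\leq r(q,a)+r(q,b)\leq3r+\tfrac34r\leq4r.\qquad\Box$$

### 5.2 The fixed point theorem

It remains to iterate. This last step is familiar from the method of asymptotic centres, as in [Domínguez Benavides and Lorenzo Ramírez, 2004].

**Theorem 5.2** *Let $C$ be a non-empty closed bounded convex subset of a superreflexive Banach space. Let $T$ assign to each $x\in C$ a non-empty compact subset $Tx$ of $C$, with $H(Tx,Tx')\leq\|x-x'\|$ for all $x,x'\in C$. Then there is an $x\in C$ with $x\in Tx$.*

*More precisely, if $a\in C$ and $(x_n)$ is a sequence in $C$ with $d(x_n,Tx_n)\to0$, then $x$ can be chosen so that*
$$\|x-a\|\leq16\liminf_n\|x_n-a\|.$$

*Proof*: Such sequences exist by Proposition 3.2, so it suffices to prove the second statement. Put $a_0=a$ and $r=\liminf_n\|x_n-a\|$. The image of $\mathcal U$ under a suitable subsequence of $(x_n)$ is an almost fixed ultrafilter $q_0$ with $r(q_0,a_0)=r$. Repeated use of Proposition 5.1 gives almost fixed ultrafilters $q_i$ and points $a_i\in C$ with
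$$r(q_i,a_i)\leq(\tfrac34)^ir,\qquad\|a_{i+1}-a_i\|\leq4(\tfrac34)^ir.$$
Thus $(a_i)$ converges to some $x\in C$ with $\|x-a\|\leq16r$. Since $e$ is 2-Lipschitz and tends to $0$ along $q_i$, we have $e(a_i)\leq2\,r(q_i,a_i)$. Hence $e(x)=0$, and $x\in Tx$ because $Tx$ is closed. $\Box$

The hypothesis on the space cannot be replaced by weak compactness of $C$, even for single-valued maps [Alspach, 1981].

### 5.3 Examples and a variant

**Example 5.3 (Renormings)** Superreflexivity is invariant under isomorphism. So Theorem 5.2 holds for every equivalent norm on a Hilbert space, or on $L_s$ with $1<s<\infty$. This includes the norms $\max\{\|x\|_2,\beta\|x\|_\infty\}$ on $\ell_2$, which lack normal structure for $\beta\geq\sqrt2$.

**Example 5.4 (Uniformly non-square spaces)** These spaces are superreflexive [James, 1972; Enflo, 1972]. The theorem of [García-Falset *et al.*, 2006] therefore extends to compact-valued maps. In the special case of uniformly smooth spaces, this removes the convexity of the values assumed in [Domínguez Benavides and Gavira, 2007].

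**Example 5.5 (Reflexive subspaces of $L_1$)** Each of these embeds isomorphically in some $L_s$ with $1<s\leq2$ [Rosenthal, 1973]. So the theorem of [Maurey, 1981] also extends to compact-valued maps.

When $T$ is single-valued, so are its resolvents, and we can compare composites that differ in just one factor. This takes us outside the class of reflexive spaces. The decomposition into weakly null differences in the following proof is borrowed from [Kalton and Randrianarivony, 2008].

**Proposition 5.6** *Suppose that $(X,\|\cdot\|)$ has an equivalent norm $|\cdot|$ for which there are $s>1$ and $c>0$ with*
$$\limsup_i|x+x_i|^s\leq|x|^s+c\,\limsup_i|x_i|^s\tag{7}$$
*for every $x\in X$ and every bounded weakly null net $(x_i)$. Then every single-valued $\|\cdot\|$-nonexpansive self-map of a non-empty weakly compact convex subset of $X$ has a fixed point. In particular this holds for every equivalent norm on $c_0$.*

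*Proof*: We may assume $|\cdot|\leq\|\cdot\|$. By Zorn's lemma we may also assume that the domain $C$ of the map $T$ is minimal among the non-empty weakly compact convex $T$-invariant sets. The Goebel–Karlovitz lemma [Goebel and Kirk, 1990] then says that $\|x_n-z\|\to D$ for every $z\in C$ and every sequence $(x_n)$ in $C$ with $e(x_n)\to0$. We must show that $D=0$.

Fix $a\in C$ and $N\geq2$. Define functions of $(n_N,\dots,n_1)$ by
$$y_1=R_{n_1}(a),\qquad y_k=R_{n_k}\big(\tfrac1ka+(1-\tfrac1k)y_{k-1}\big)\quad(2\leq k\leq N).$$
By Proposition 3.2, $\|y_k-y_{k-1}\|\leq D/k+n_kD/n_{k-1}$ for $k\geq2$. Moreover $y_N$ depends on $y_k$ with Lipschitz constant $\prod_{i=k+1}^N(1-\frac1i)=k/N$. Replacing $n_k$ by $n_k'$ therefore moves $y_N$ by at most
$$\frac kN\Big(\frac{2D}k+\frac{(n_k+n_k')D}{n_{k-1}}\Big)\tag{8}$$
if $k\geq2$, and by at most $D/N$ if $k=1$.

Put $h_0=y_N$, and let $h_k$ be the weak limit of $h_{k-1}$ as $n_k\to\mathcal U$. Thus $h_k$ depends only on $n_{k+1},\dots,n_N$, and $h_N$ is a point of $C$. By (8) and weak lower semicontinuity of the norm, replacing $n_k$ by $n_k'$ moves $h_{k-1}$ by at most $2D/N$. Letting $n_k'\to\mathcal U$, we see that $v_k=h_{k-1}-h_k$ has norm at most $2D/N$. It depends only on $n_k,\dots,n_N$, and is weakly null as $n_k\to\mathcal U$.

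Write $L=\lim_{n_N\to\mathcal U}\cdots\lim_{n_1\to\mathcal U}$. Since $y_N-h_N=v_N+\dots+v_1$, applying (7) once in each variable gives
$$L\,|y_N-h_N|^s\leq cN(2D/N)^s.$$
But $e(y_N)\leq D/n_N$, so the Goebel–Karlovitz lemma gives $L\|y_N-h_N\|=D$. The two norms are equivalent and $N$ is arbitrary, so $D=0$.

Finally, the usual norm of $c_0$ satisfies $\limsup_i|x+x_i|\leq\max\{|x|,\limsup_i|x_i|\}$ for bounded weakly null nets. This implies (7) with $s=2$ and $c=1$. $\Box$

The comparison (8) is not available for the arbitrary selections $b_n$ of Section 4, and we do not know whether Proposition 5.6 extends to compact-valued maps.
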